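\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\vp}{\varepsilon}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Embeddings into existentially closed $C^*$-algebras\\ and a converse to the Junge--Pisier theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a family of separable $C^*$-algebras fits into a single separable $C^*$-algebra if and only if their finite dimensional subspaces form a separable set for the completely bounded Banach--Mazur distance. Thus the obstruction found by Junge and Pisier is the only one. It even suffices that the algebras be completely isomorphic to subspaces of one separable operator space. We deduce this from an analogue of Kirchberg's embedding theorem that holds in every existentially closed $C^*$-algebra. It also follows that the separable existentially closed $C^*$-algebras are classified by their operator space structure.
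\end{abstract}

The purpose of this note is to determine which families of separable $C^*$-algebras can be realized as $C^*$-subalgebras of one separable $C^*$-algebra.

Two classical theorems bear on this question. By Kirchberg's embedding theorem \cite{KP}, all separable exact $C^*$-algebras embed in the Cuntz algebra $\mathcal O_2$. On the other hand, Junge and Pisier \cite{JP} proved that no separable $C^*$-algebra contains all the separable ones. Their reason is a linear one. The finite dimensional subspaces of a separable $C^*$-algebra form a separable set for the distance $d_{cb}$, while the set of all $3$-dimensional operator spaces is not separable. This raises the question whether the multiplication creates further obstructions. We have not seen it stated in print in this generality, and we know of no earlier answer, even for the family of separable $C^*$-algebras with the local lifting property (in short LLP).

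For linear embeddings the situation is understood. The non-commutative Gurarii space of Oikhberg \cite{Oi} contains every separable $1$-exact operator space completely isometrically (Lupini \cite{Lu}). Pisier \cite{P3} obtained such a universal space for each separable class of finite dimensional operator spaces that is stable under quotients and $\ell_1$-sums. However, these embeddings are not multiplicative, even when the embedded space is a $C^*$-algebra.

We prove that there is no further obstruction (Theorem \ref{fam}). \emph{A family of separable $C^*$-algebras fits into one separable $C^*$-algebra if and only if their finite dimensional subspaces form a $d_{cb}$-separable set, and also if and only if all of them embed completely isomorphically into one separable operator space.} No uniform bound on the isomorphism constants is required. The result applies for instance to the algebras with the LLP, to all the semisplit extensions of one given algebra by another, and to all the reduced crossed products of a given algebra by exact groups.

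The enveloping algebra will be existentially closed, a notion studied for $C^*$-algebras by Goldbring and Sinclair \cite{GoS}. Every separable $C^*$-algebra sits in a separable existentially closed one. Our main result (Theorem \ref{emb}) says that \emph{a separable $C^*$-algebra $A$ is $*$-isomorphic to a subalgebra of an existentially closed $C^*$-algebra $B$ as soon as its finite dimensional subspaces embed linearly in $B$ with bounded cb-distortion}. It is enough that the distortion on the span of the words of length at most $m$ grow subexponentially in $m$. Note that $A$ is not assumed exact. As a consequence (Theorem \ref{cla}), \emph{two separable existentially closed $C^*$-algebras are $*$-isomorphic as soon as they are completely isomorphic}.

The proof has three ingredients. The first is that two tuples of unitaries with nearly the same matrix norms admit faithful representations that are close in norm. This is essentially due to Gerhold, Pandey, Shalit and Solel \cite{GPSS} (see also \cite{GeS}), following Haagerup and R\o rdam \cite{HR}. The second is that a large distortion on long words leaves only a small distortion on the generators. The third is that the relevant cb-estimates, which involve matrices of all sizes, follow from finitely many norm inequalities in a few auxiliary variables. Existential closedness then lets us improve an approximate embedding while moving it very little. The successive approximation follows the pattern of the argument of Kubi\'s and Solecki \cite{KS} for the Gurarii space.

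The paper is organized as follows. In \S\ref{ec} we recall what we need on existentially closed algebras. In \S\ref{tools} we compare two distances between tuples of unitaries. The embedding theorem is proved in \S\ref{main} and the classification in \S\ref{uniq}. In \S\ref{families} we return to families of $C^*$-algebras.

\medskip
\noindent{\bf Notation and general background}
\medskip

\noindent We write f.d.\ for finite dimensional and o.s.\ for operator space, and refer to \cite{Pa,P1} for the basic theory. An \emph{embedding} of $C^*$-algebras is an injective $*$-homomorphism. The \emph{density} of a metric space is the least cardinal of a dense subset. For f.d.\ o.s.\ $E,F$ and an o.s.\ $Z$ we set
$$d_{cb}(E,F)=\inf\|w\|_{cb}\|w^{-1}\|_{cb},\qquad d_{SZ}(E)=\inf\{d_{cb}(E,F)\mid F\subset Z\},$$
where $w$ runs over the isomorphisms from $E$ to $F$. Sets of f.d.\ o.s.\ are metrized by $\log d_{cb}$. Clearly $d_{SZ}(E')\le d_{SZ}(E)$ if $E'\subset E$. An o.s.\ $X$ \emph{locally embeds} in $Z$ if $d_{SZ}(E)=1$ for all f.d.\ $E\subset X$.

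If $E$ is a subspace of a $C^*$-algebra, $E^{[m]}$ denotes the span of the products of at most $m$ factors, each of which is an element of $E$ or the adjoint of one. Throughout, $H=\ell_2$.

\begin{rem}[About perturbation]\label{pert}
If $(x_j)$ is a basis of a f.d.\ subspace $E\subset Z$ and $y_j\to x_j$ in $Z$, then $d_{cb}(E,{\rm span}(y_j))\to1$. Hence the f.d.\ subspaces of an o.s.\ of infinite density $\kappa$ form a set of density at most $\kappa$.
\end{rem}

\begin{rem}[About ample representations]\label{voic}
A representation $\pi$ of a separable unital $C^*$-algebra on a separable Hilbert space is \emph{ample} if it is unital and faithful and its range contains no non-zero compact operator. Ample representations exist, and their restrictions to unital subalgebras are ample. Voiculescu's theorem \cite{V} (see \cite[\S1.7]{BO}) says that if $\pi$ is ample and $\sigma$ is any unital representation on a separable Hilbert space, then $\pi$ and $\pi\oplus\sigma$ are approximately unitarily equivalent, pointwise in norm. In particular, any two ample representations are approximately unitarily equivalent.
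\end{rem}

\begin{rem}[About complete contractions]\label{cc}
Let $A$ be a separable unital $C^*$-algebra, $E\subset A$ a subspace and $w:E\to B(H)$ a complete contraction. By the extension and factorization theorems \cite[Th.~8.2 and 8.4]{Pa}, $w$ extends to a complete contraction on $A$ of the form
\begin{equation}\label{fact}
a\mapsto V^*\sigma(a)W,
\end{equation}
where $\sigma$ is a unital representation on a separable space $K$ and $V,W:H\to K$ are contractions. Adding two more summands to $\sigma$, we may take $V,W$ to be isometries.

Now let $\pi:A\to B(H)$ be ample. By Remark \ref{voic} there are isometries $J_k:K\to H$ with $J_k^*\pi(a)J_k\to\sigma(a)$ for all $a$. Therefore $w$ is a pointwise norm limit of maps $a\mapsto V_k^*\pi(a)W_k$, where $V_k,W_k\in B(H)$ are isometries.
\end{rem}

\section{Existentially closed $C^*$-algebras}\label{ec}

In this section all algebras and inclusions are unital, with $1\ne0$. By a $*$-polynomial over $B$ we mean a finite sum of products of elements of $B$, of non-commuting variables $X_1,\dots,X_m$ and of their adjoints.

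\begin{dfn}[see \cite{GoS}]
A $C^*$-algebra $B$ is \emph{existentially closed} (in short e.c.) if for any $C^*$-algebra $D\supset B$, any $x\in D^m$, any finite set of $*$-polynomials $p_l$ over $B$ and any $\vp>0$, there is $x'\in B^m$ such that
$$\big|\,\|p_l(x')\|-\|p_l(x)\|\,\big|<\vp\quad\text{for all } l.$$
\end{dfn}

The next statement is standard.

\begin{pro}\label{exist}
Let $\kappa$ be an infinite cardinal. Any $C^*$-algebra $B_1$ of density at most $\kappa$ is contained in an e.c.\ $C^*$-algebra of density at most $\kappa$.
\end{pro}

\begin{proof}
Suppose that $B_n$ is given, with a dense subset of cardinal at most $\kappa$. There are at most $\kappa$ finite systems of inequalities $r<\|p(X)\|<s$ with $r,s$ rational and with the coefficients of $p$ in this subset. We go through them by transfinite induction, taking completed unions at limit stages. If the system at hand has a solution in some extension of the current algebra, we pass to the algebra generated by the current one and such a solution. This produces $B_{n+1}\supset B_n$, of density at most $\kappa$.

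Let $B=\overline{\bigcup B_n}$. Any of these systems that is solvable in an extension of $B$ was solvable in an extension of the current algebra when its turn came, so it is solvable in $B$. Since a system may include bounds on the $\|X_j\|$, approximating the coefficients shows that $B$ is e.c.
\end{proof}

We will use existential closedness through the following consequence of the push-out construction.

\begin{lem}\label{push}
Let $B$ be e.c., and let $B_0$ be a $C^*$-subalgebra both of $B$ and of a $C^*$-algebra $D$. Let $p_l$ be finitely many $*$-polynomials over $B_0$, and let $x\in D^m$ satisfy $\|p_l(x)\|<r_l$ for all $l$. Then there is $x'\in B^m$ with $\|p_l(x')\|<r_l$ for all $l$, such that $x_j'$ is a unitary (resp.\ a contraction) whenever $x_j$ is.
\end{lem}

\begin{proof}
Both $B$ and $D$ embed in the full amalgamated free product $B*_{B_0}D$ (see \cite{Bl,Pe}). Apply the definition to this extension of $B$, after adding $X_j$, $X_j^*X_j-1$ and $X_jX_j^*-1$ to the list of polynomials. If $x_j$ is unitary, replace $x'_j$ by its polar part. If it is only a contraction, rescale $x'_j$. These changes tend to $0$ with $\vp$, and the $p_l$ are uniformly continuous on bounded sets.
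\end{proof}

\begin{rem}\label{sum}
An e.c.\ algebra $B$ contains a (non-unital) copy of $B\oplus B$. Indeed, using $D=B\otimes_{\min}B(H)$ we find a row $s=(s_1,s_2)$ over $B$ with $\|s^*s-I_2\|<1$. Replacing $s$ by $s(s^*s)^{-1/2}$, we get isometries with orthogonal ranges. Then $(b_1,b_2)\mapsto s_1b_1s_1^*+s_2b_2s_2^*$ is an embedding.
\end{rem}

\section{Main tools}\label{tools}

Let $u=(u_1,\dots,u_d)$ and $v=(v_1,\dots,v_d)$ be tuples of unitaries in two unital $C^*$-algebras. We put $u_0=1$, $v_0=1$ and
$$\Delta(u,v)=\sup\Big|\ \Big\|\sum_{j=0}^d a_j\otimes u_j\Big\|-\Big\|\sum_{j=0}^d a_j\otimes v_j\Big\|\ \Big|,$$
where the supremum runs over all $k$ and all $a_j\in M_k$ with $\sum\|a_j\|\le1$.

For tuples $x,y$ of operators on two Hilbert spaces, let
$$\dist(x,y)=\inf_U\max_j\|Ux_jU^*-y_j\|,$$
where $U$ runs over the unitaries between these spaces. This satisfies the triangle inequality. It does not increase when we add the same direct summand to $x$ and $y$, or when we pass to the countable multiples $x^\infty$ and $y^\infty$. We set
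$$\rho(u,v)=\dist(\pi(u),\pi'(v)),$$
where $\pi,\pi'$ are ample representations of $C^*(u)$ and $C^*(v)$. By Remark \ref{voic} their choice does not matter. This is the Haagerup--R\o rdam distance of \cite{GPSS}.

The following lemma is a variant of \cite[Th.~2.6]{GPSS} and \cite[Th.~2.1]{GeS}. We include a proof.

\begin{lem}\label{close}
For any $d$-tuples of unitaries we have $\rho(u,v)\le32\big((d+1)\Delta(u,v)\big)^{1/4}$.
\end{lem}

\begin{proof}
We may assume that $C^*(u)$ and $C^*(v)$ act amply on $H$. Let $\delta>0$ satisfy $(d+1)\Delta(u,v)\le\delta^2$. For any matrices $a_j$ we have
\begin{align*}
\Big\|\sum a_j\otimes u_j\Big\|&\le\Big\|\sum a_j\otimes v_j\Big\|+\delta^2\max\|a_j\|\\
&\le(1+\delta)\max\Big\{\Big\|\sum a_j\otimes v_j\Big\|,\ \delta\max\|a_j\|\Big\}.
\end{align*}
Let $(e_j)_{j=0}^d$ be the canonical basis of $\ell_\infty^{d+1}$. The last inequality means that $v_j\oplus\delta e_j\mapsto(1+\delta)^{-1}u_j$ is a complete contraction on a subspace of $C^*(v)\oplus\ell_\infty^{d+1}$. Extend it to the whole algebra and restrict the extension to the first summand. We obtain a complete contraction $S:C^*(v)\to B(H)$ with
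$$\|S(v_j)-u_j\|\le2\delta\qquad(0\le j\le d).$$
Write $S=V^*\sigma(\cdot)W$ as in \eqref{fact}, with $V,W$ isometries. For a unit vector $\xi$,
$$\|\sigma(v_j)W\xi-Vu_j\xi\|^2=2-2\,{\rm Re}\,\langle S(v_j)\xi,u_j\xi\rangle\le4\delta .$$
Taking $j=0$ gives $\|W-V\|\le2\sqrt\delta$. Hence, with $\vp=4\sqrt\delta$,
$$\|\sigma(v_j)W-Wu_j\|\le\vp .$$
Since $\sigma(v_j)$ and $u_j$ are unitary, we also have $\|W^*\sigma(v_j)-u_jW^*\|\le\vp$. Let $P=WW^*$ and $z_j=(1-P)\sigma(v_j)(1-P)$. Then
$$\sigma(v_j)-Wu_jW^*-z_j=(\sigma(v_j)W-Wu_j)W^*+W(W^*\sigma(v_j)-u_jW^*)(1-P).$$
Viewing $z$ as a tuple on the range of $1-P$, we get $\dist(\sigma(v),u\oplus z)\le2\vp$.

By Remark \ref{voic}, $\dist(v,v\oplus\sigma(v)^\infty)=0$. So the tuple $y=v\oplus u^\infty\oplus z^\infty$ satisfies $\dist(v,y)\le2\vp$. But $y$ is unitarily equivalent to $u\oplus y$, and therefore
$$\dist(v,u\oplus v)\le\dist(v,y)+\dist(u\oplus y,u\oplus v)\le4\vp .$$
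Exchanging $u$ and $v$ gives $\dist(u,u\oplus v)\le4\vp$. Thus $\rho(u,v)\le8\vp=32\sqrt\delta$.
\end{proof}

Let $G_m$ be the set of elements of length at most $m$ in the free group $\F_d$. For $g\in\F_d$ we denote by $g(u)$ the corresponding word in the $u_j$ and $u_j^*$.

\begin{lem}\label{root}
Let $n\ge1$ and $\vp>0$. Assume that for all matrices $(b_g)_{g\in G_{2n}}$ with $\sum\|b_g\|\le1$ we have
\begin{equation}\label{long}
\Big\|\sum b_g\otimes g(u)\Big\|\le(1+\vp)^{2n}\Big\|\sum b_g\otimes g(v)\Big\|+\vp^{2n},
\end{equation}
and that the same holds with $u$ and $v$ exchanged. Then $\Delta(u,v)\le2\vp$.
\end{lem}

\begin{proof}
Let $g_0=1$, let $g_1,\dots,g_d$ be the free generators, and let $y=\sum a_j\otimes g_j\in M_k\otimes\CC[\F_d]$ with $\sum\|a_j\|\le1$. Then $(y^*y)^n=\sum_{g\in G_{2n}}b_g\otimes g$ with $\sum\|b_g\|\le1$. By the $C^*$-identity, \eqref{long} reads
$$\|y(u)\|^{2n}\le(1+\vp)^{2n}\|y(v)\|^{2n}+\vp^{2n}.$$
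Since $\|y(v)\|\le1$, it follows that $\|y(u)\|\le(1+\vp)\|y(v)\|+\vp\le\|y(v)\|+2\vp$. We conclude by symmetry.
\end{proof}

\section{The embedding theorem}\label{main}

\begin{thm}\label{emb}
Let $B$ be an e.c.\ $C^*$-algebra and let $A$ be a separable $C^*$-algebra. The following are equivalent.
\begin{itemize}
\item[\rm(i)] $A$ embeds in $B$, unitally if $A$ is unital.
\item[\rm(ii)] $A$ is completely isomorphic to a subspace of $B$.
\item[\rm(iii)] $A$ locally embeds in $B$.
\item[\rm(iv)] For any f.d.\ $E\subset A$ we have $\liminf_{m\to\infty}d_{SB}(E^{[m]})^{1/m}=1$.
\end{itemize}
\end{thm}

Obviously (i) implies (ii) and (iii), and each of these implies (iv). The proof of (iv) $\Rightarrow$ (i) rests on the next lemma.

\begin{lem}\label{step}
Assume that $A$ is unital and satisfies {\rm(iv)}. Let $u=(u_1,\dots,u_d)$ be unitaries in $A$, let $0\le c\le d$ and $r,r'>0$. Let $x_1,\dots,x_c$ be unitaries in $B$ such that
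$$\rho\big((x_1,\dots,x_c),(u_1,\dots,u_c)\big)<r$$
(this is void if $c=0$). Then there is a $d$-tuple $x'$ of unitaries in $B$ such that
$$\rho(x',u)<r'\quad\text{and}\quad\|x'_j-x_j\|<r\quad(1\le j\le c).$$
\end{lem}

\begin{proof}
Choose $\vp>0$ with $32(2(d+1)\vp)^{1/4}<r'$. Let $E={\rm span}(1,u_1,\dots,u_d)$, so that $E^{[m]}={\rm span}\{g(u)\mid g\in G_m\}$. By (iv) there is $m\ge2$ with $d_{SB}(E^{[m]})<(1+\vp)^{m/2}$. Let $2n$ be the even number in $\{m-1,m\}$, and put
$$\lambda=(1+\vp)^{2n},\qquad\eta=\vp^{2n}/\lambda .$$
Then $d_{SB}(E^{[2n]})<\lambda$. So there is an injective linear map $w:E^{[2n]}\to B$ with $\|w\|_{cb}\le1$ whose inverse, defined on its range, satisfies $\|w^{-1}\|_{cb}\le\lambda$. Let $t_g=w(g(u))$ for $g\in G_{2n}$.

Let $B_0\subset B$ be the unital $C^*$-algebra generated by the $x_j$ and the $t_g$. Consider the following system over $B_0$, whose unknowns are unitaries $X_1,\dots,X_d$ and contractions $V,W,V',W'$:
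\begin{align}
\|X_j-x_j\|&<r &&(1\le j\le c),\label{s1}\\
\|t_g-V^*g(X)W\|&<\eta &&(g\in G_{2n}),\label{s2}\\
\|g(X)-\lambda V'^*t_gW'\|&<\eta &&(g\in G_{2n}).\label{s3}
\end{align}

We first solve it in $B(H)$, where we let $B_0$ act amply. Take an ample representation $\pi$ of $A$ on $H$. By the assumption on $\rho$, after conjugating $\pi$ by a unitary we may assume that $X_j=\pi(u_j)$ satisfies \eqref{s1}. Remark \ref{cc}, applied to $\pi$ and to $w:E^{[2n]}\to B_0\subset B(H)$, gives $V,W$ satisfying \eqref{s2}. The same remark, applied to $B_0\subset B(H)$ and to the complete contraction $\lambda^{-1}\pi w^{-1}$, gives $V',W'$ satisfying \eqref{s3}.

By Lemma \ref{push} the system has a solution in $B$. Let $x'$ be its unitary part, and let $(b_g)$ be matrices with $\sum\|b_g\|\le1$. By \eqref{s3} and $\|w\|_{cb}\le1$,
$$\Big\|\sum b_g\otimes g(x')\Big\|\le\lambda\Big\|\sum b_g\otimes t_g\Big\|+\eta\le\lambda\Big\|\sum b_g\otimes g(u)\Big\|+\eta .$$
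By $\|w^{-1}\|_{cb}\le\lambda$ and \eqref{s2},
$$\Big\|\sum b_g\otimes g(u)\Big\|\le\lambda\Big\|\sum b_g\otimes t_g\Big\|\le\lambda\Big\|\sum b_g\otimes g(x')\Big\|+\lambda\eta .$$
As $\eta\le\lambda\eta=\vp^{2n}$, Lemma \ref{root} gives $\Delta(x',u)\le2\vp$. Then Lemma \ref{close} gives $\rho(x',u)<r'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{emb}]
Assume (iv), and suppose first that $A$ is unital. Let $(u_j)_{j\ge1}$ be unitaries generating $A$. Applying Lemma \ref{step} repeatedly, we obtain for each $k\ge1$ a $k$-tuple $x^{k}$ of unitaries in $B$ such that
$$\rho\big(x^{k},(u_1,\dots,u_k)\big)<2^{-k}\quad\text{and}\quad\|x_j^{k+1}-x_j^{k}\|<2^{-k}\quad(j\le k).$$
By the second condition, $x_j=\lim_kx_j^{k}$ exists in $B$. Let $p$ be a $*$-polynomial with scalar coefficients. By the first condition, $\big|\,\|p(x^k)\|-\|p(u)\|\,\big|\le C_p2^{-k}$ for all large $k$, where $C_p$ depends only on $p$. Hence $\|p(x)\|=\|p(u)\|$. So $u_j\mapsto x_j$ extends to a unital embedding of $A$ in $B$.

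If $A$ is not unital, it suffices to check that its unitization satisfies (iv). Any f.d.\ subspace $F$ of the unitization lies in $\CC1+E$ for some f.d.\ $E\subset A$, and then $F^{[m]}\subset\CC1+E^{[m]}$. The map $\mu1+a\mapsto(\mu,a)$ from the latter space to $\CC\oplus_\infty E^{[m]}$ has cb-norm at most $2$, and so has its inverse. By Remark \ref{sum} we get $d_{SB}(F^{[m]})\le4\,d_{SB}(E^{[m]})$.
\end{proof}

\begin{rem}[On the growth condition]
The theorem gives a dichotomy. Either $A$ embeds in $B$, or there are a f.d.\ $E\subset A$ and $\theta>1$ such that $d_{SB}(E^{[m]})\ge\theta^m$ for all large $m$. Faster than exponential growth never occurs, because any two $N$-dimensional o.s.\ are at distance at most $N$ (see \cite[Ch.~7]{P1}) and $\dim E^{[m]}\le(2\dim E+1)^m$. So ``subexponential'' cannot be replaced by ``at most exponential'' in (iv). Otherwise a separable e.c.\ algebra would contain all separable $C^*$-algebras, contrary to \cite{JP}.
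\end{rem}

\section{Classification of existentially closed algebras}\label{uniq}

By Proposition \ref{exist} and \cite{JP} there are uncountably many non-isomorphic separable e.c.\ $C^*$-algebras. We now show that their f.d.\ subspaces tell them apart. The following lemma is a standard feature of e.c.\ algebras (compare \cite{GoS}).

\begin{lem}\label{aue}
Any two unital embeddings $\varphi,\psi$ of a separable unital $C^*$-algebra $A$ in an e.c.\ algebra $B$ are approximately unitarily equivalent in $B$.
\end{lem}

\begin{proof}
Let $B_0=C^*(\varphi(A),\psi(A))$ act amply on $H$. Then $\varphi$ and $\psi$ are ample representations. By Remark \ref{voic}, for any finite $F\subset A$ and $\vp>0$ the system $\|X\varphi(a)X^*-\psi(a)\|<\vp$ $(a\in F)$ has a unitary solution in $B(H)$. By Lemma \ref{push} it has one in $B$.
\end{proof}

\begin{thm}\label{cla}
For separable e.c.\ $C^*$-algebras $B_1,B_2$ the following are equivalent.
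\begin{itemize}
\item[\rm(i)] They are $*$-isomorphic.
\item[\rm(ii)] They are completely isomorphic as operator spaces.
\item[\rm(iii)] Each one is completely isomorphic to a subspace of the other.
\item[\rm(iv)] Each one locally embeds in the other.
\end{itemize}
\end{thm}

\begin{proof}
Clearly (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii) and (i) $\Rightarrow$ (iv). If (iii) or (iv) holds, Theorem \ref{emb} gives unital embeddings $\varphi:B_1\to B_2$ and $\psi:B_2\to B_1$. By Lemma \ref{aue}, $\psi\varphi$ and $\varphi\psi$ are approximately unitarily equivalent to the identity maps. Elliott's intertwining theorem \cite[Cor.~2.3.4]{R} says that two separable unital $C^*$-algebras related by such a pair of $*$-homomorphisms are isomorphic.
\end{proof}

\section{Families of $C^*$-algebras}\label{families}

The case $\kappa=\aleph_0$ of the next theorem is the converse to \cite{JP} announced in the introduction.

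\begin{thm}\label{fam}
Let $\mathcal A$ be a family of separable $C^*$-algebras and let $\kappa$ be an infinite cardinal. The following are equivalent.
\begin{itemize}
\item[\rm(i)] There is a $C^*$-algebra of density at most $\kappa$ in which every $A\in\mathcal A$ embeds.
\item[\rm(ii)] There is an o.s.\ of density at most $\kappa$ that contains a completely isomorphic copy of every $A\in\mathcal A$.
\item[\rm(iii)] The set of all f.d.\ subspaces of members of $\mathcal A$ has density at most $\kappa$ for $d_{cb}$.
\item[\rm(iv)] There is an o.s.\ $Z$ of density at most $\kappa$ such that $\liminf_md_{SZ}(E^{[m]})^{1/m}=1$ for every $A\in\mathcal A$ and every f.d.\ $E\subset A$.
\end{itemize}
In {\rm(i)} the algebra can be taken unital, with the unital members of $\mathcal A$ embedded unitally.
\end{thm}

\begin{proof}
The implications (i) $\Rightarrow$ (ii) $\Rightarrow$ (iv) are obvious, and (i) $\Rightarrow$ (iii) is Remark \ref{pert}. For (iii) $\Rightarrow$ (iv), let $Z$ be the $c_0$-sum of a dense subset of cardinal at most $\kappa$.

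Assume (iv). The unital $C^*$-algebra generated by $Z$ in any completely isometric representation has density at most $\kappa$. By Proposition \ref{exist} it lies in an e.c.\ algebra $B$ of density at most $\kappa$. Since $d_{SB}\le d_{SZ}$, Theorem \ref{emb} shows that every $A\in\mathcal A$ embeds in $B$.
\end{proof}

\begin{rem}
The matrix norms are essential in (ii), since $C[0,1]$ contains every separable Banach space isometrically. Nor can subspaces be replaced by quotients, since every separable unital $C^*$-algebra is a quotient of $\mathscr C=C^*(\F_\infty)$.
\end{rem}

We give three applications. In each of them the linear structure is easy to control, although the multiplication is not.

\begin{cor}
Any e.c.\ algebra containing $\mathscr C$ contains every separable $C^*$-algebra that has the LLP or is exact. In particular, all these algebras embed in one separable $C^*$-algebra.
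\end{cor}

\begin{proof}
A $C^*$-algebra with the LLP locally embeds in $\mathscr C$ (see \cite{JP} and \cite[\S3]{P2}). This applies to the matrix algebras, and hence exact $C^*$-algebras also locally embed in $\mathscr C$. Now use Theorem \ref{emb} and Proposition \ref{exist}.
\end{proof}

We do not claim that the enveloping algebra obtained here has the LLP.

\begin{cor}
Let $A$ and $J$ be separable $C^*$-algebras. There is a separable $C^*$-algebra that contains the middle term $C$ of every extension $0\to J\to C\to A\to0$ admitting a completely bounded linear section.
\end{cor}

\begin{proof}
Each such $C$ is completely isomorphic to $J\oplus_\infty A$, so (ii) in Theorem \ref{fam} holds.
\end{proof}

\begin{cor}
Let $A$ be a separable $C^*$-algebra. There is a separable $C^*$-algebra that contains $A\rtimes_{\alpha,r}\Gamma$ for every countable exact group $\Gamma$ and every action $\alpha$ of $\Gamma$ on $A$.
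\end{cor}

\begin{proof}
By Theorem \ref{fam} it suffices to show that these crossed products locally embed in $A\otimes K(H)$. We recall the usual argument. Fix a finite set $S\subset\Gamma$ and $0<\vp<1/|S|$. By exactness \cite[Th.~5.1.6]{BO} there are a finite set $F\subset\Gamma$ and unit vectors $\zeta_t\in\ell_2(\Gamma)$ supported in $Ft$, such that $|1-\langle\zeta_t,\zeta_{st}\rangle|\le\vp$ for all $s\in S$ and $t\in\Gamma$.

In the regular representation, $x=\sum_{s\in S}a_s\lambda_s$ is the $\Gamma\times\Gamma$ matrix $x_{t,r}=\alpha_{t^{-1}}(a_{tr^{-1}})$. Let $\Phi_g(x)\in M_{|F|}(A)$ be its compression to $F^{-1}g$. It is obtained from $\Phi_1(x)$ by applying $\alpha_{g^{-1}}$ to each entry, so it has the same norm. The matrix $(\langle\zeta_r,\zeta_t\rangle x_{t,r})$ is the compression of $\bigoplus_g\Phi_g(x)$ by the isometry $\delta_t\mapsto\delta_t\otimes\zeta_t$. It differs from $x$ by at most $\vp\sum\|a_s\|\le\vp|S|\|x\|$. Hence
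$$(1-\vp|S|)\|x\|\le\|\Phi_1(x)\|\le\|x\| .$$
The same holds with $M_k(A)$ in place of $A$. As $S$ and $\vp$ are arbitrary, Remark \ref{pert} completes the proof.
\end{proof}

Lastly, when a family does not fit into a separable algebra, a subfamily of cardinal $\aleph_1$ already fails in a strong way.

\begin{cor}
Let $\mathcal A$ be a family of separable $C^*$-algebras that do not all embed in one separable $C^*$-algebra. Then $\mathcal A$ has a subfamily $\mathcal A'$ of cardinal $\aleph_1$ such that any separable o.s.\ contains completely isomorphic copies of only countably many members of $\mathcal A'$.
\end{cor}

\begin{proof}
By Theorem \ref{fam} there are $\vp>0$ and f.d.\ spaces $E_i\subset A_i\in\mathcal A$ $(i<\omega_1)$ with $d_{cb}(E_i,E_j)>1+\vp$ for $i\ne j$. By Remark \ref{pert} each algebra occurs only countably often among the $A_i$, so we may assume that they are distinct. Let $\mathcal A'=\{A_i\}$. The members of $\mathcal A'$ that embed completely isomorphically in a given separable o.s.\ satisfy (ii) in Theorem \ref{fam}, and hence (iii), with $\kappa=\aleph_0$. So there are only countably many of them.
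\end{proof}

\end{document}
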